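\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\proper}[1]{\overline{#1}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}
\title{Disconnected Flip Graphs and Baues Posets in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the generalized
Baues conjecture for triangulations fails in every dimension $d\ge4$.
The proof starts from $48$ points in general position in~$\R^4$ whose
Baues poset and whose flip graph are both disconnected. A variant of Rambau's
Suspension Lemma extends the failure to larger configurations with repeated
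points. Disconnected flip
graphs were previously known from dimension five on, and disconnected Baues
posets of point sets from dimension six on.
\end{abstract}

\maketitle

\section{Introduction}

A family of posets can often be understood through a map that forgets one
element of the underlying ground set. Such a map usually sends some proper
elements to the top element. The Suspension Lemma of
\textsc{Rambau}~\cite{Rambau1997} turns this defect into an advantage: with two
sections of the map, one green and one red, it recognizes the larger poset as
a suspension of the smaller one. An induction that starts with a sphere then
produces spheres. In this note we run such an induction for posets of
subdivisions of point configurations, starting with a disconnected space, to
extend our main example to larger configurations with repeated points.

The \emph{generalized Baues problem} of \textsc{Billera}, \textsc{Kapranov} \&
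\textsc{Sturmfels}~\cite{BKS1994}, in the case of triangulations, asks whether
the proper subdivisions of $n$ points in~$\R^d$ always form a poset with the
homotopy type of an $(n-d-2)$-sphere. A companion question asks whether any
two triangulations are connected by flips. Both answers are positive in the
plane. \textsc{Santos} showed that the first is negative in dimension six and
the second in dimension five~\cite{Santos2006,Santos2005}. We show that both
are negative in dimension four, even in general position. Dimension three is
not settled here.

The starting configuration consists of a green and a red copy of the vertices
of the $24$-cell. The red copy is slightly larger and slightly rotated. The
orientation of the $24$-cell that we use, and the idea of triangulating the
prism over its boundary according to it, are due to
\textsc{Santos}~\cite{Santos2005}. He places this prism on the boundary of a
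$5$-polytope, where convexity shields it from all other points. Our new
observation is that the prism can be placed in the interior of a
$4$-polytope, where it shields itself. Perturbing a flip obstruction into
general position in order to disconnect a poset is a method of
\textsc{Santos}~\cite{Santos2006}, used also by \textsc{Liu}~\cite{Liu2}.

\section{The Lemma}

This section contains the variant of the Suspension Lemma that we need. The
lemma in~\cite{Rambau1997} encloses each fiber between a green and a red
element. In posets of subdivisions both colors lie at the bottom of a fiber,
so we add a third section on top. If $P$ has a greatest element $\Hat1_P$, we
write $\proper{P}=P\setminus\{\Hat1_P\}$.

\begin{Lemma}\label{lem:susp}
Let $P$ and $Q$ be finite posets with greatest elements. Let
\begin{displaymath}
  f:P\to Q\quad\text{and}\quad i,j,h:Q\to P
\end{displaymath}
be order-preserving maps. Call the image of $i$ green and the image of $j$
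red, and assume the following:
\begin{enumerate}
\item\label{itm:sections}
  Each of $f\circ i$, $f\circ j$, $f\circ h$ is the identity of~$Q$.
\item\label{itm:above}
  The inequality $p\le(h\circ f)(p)$ holds for all $p\in P$.
\item\label{itm:ideals}
  The green elements form an order ideal, and so do the red ones.
\item\label{itm:fiber}
  The fiber $f^{-1}(\Hat1_Q)$ has exactly three elements, namely
  $i(\Hat1_Q)$, $j(\Hat1_Q)$, and~$\Hat1_P$.
\end{enumerate}
Then $\proper{P}$ has the homotopy type of the suspension of~$\proper{Q}$.
\end{Lemma}

\begin{proof}
Put $P^\circ=f^{-1}(\proper{Q})$. Comparable order-preserving maps are
homotopic, by the Carrier Lemma~\cite[Section~10]{Bjoerner1995}. Hence
\ref{itm:sections} and \ref{itm:above} show that $f:P^\circ\to\proper{Q}$ is a
homotopy equivalence. It maps each of $i(\proper{Q})$ and $j(\proper{Q})$
isomorphically onto~$\proper{Q}$. So the inclusions of these two subposets
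into $P^\circ$ are homotopy equivalences as well.

By \ref{itm:ideals}, the elements strictly below $i(\Hat1_Q)$ are those of
$i(\proper{Q})$, and similarly for~$j$. By \ref{itm:fiber}, the order complex
of $\proper{P}$ therefore arises from that of $P^\circ$ by attaching one cone
over $i(\proper{Q})$ and one cone over $j(\proper{Q})$. The first cone makes
the complex contractible. Attaching a cone over a subcomplex of a contractible
complex gives the suspension of that subcomplex, up to homotopy.
\end{proof}

\section{An Application to Baues Posets}

We use the terminology of~\cite{DRS2010}. A \emph{configuration} is a finite
family $A$ of labeled points that affinely spans~$\R^d$; different labels may
occupy the same position. It is in \emph{general position} if any $d+1$ of its
points are affinely independent. A \emph{subdivision} of $A$ is a collection
of full-dimensional subsets, called \emph{cells}, whose convex hulls cover
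$\conv A$ and meet properly. This means that for any two cells $C,C'$ the set
$\conv C\cap\conv C'$ is a common face, and that it contains the same points
of $C$ as of~$C'$. Not every point has to be used.

A subdivision \emph{refines} another one if each of its cells is a subset of a
cell of the other. The resulting poset $\mathcal S(A)$ has the greatest
element~$\{A\}$, and its minimal elements are the triangulations. The
\emph{Baues poset} of $A$ is $\proper{\mathcal S(A)}$. In general position, two
triangulations differ by a \emph{flip} if they refine a subdivision in which
one cell has $d+2$ points and all other cells are simplices. The triangulations
and flips form the \emph{flip graph}.

For $d=2$ the flip graph is connected by \textsc{Lawson}~\cite{Lawson1972},
and the Baues poset is spherical by \textsc{Edelman} \&
\textsc{Reiner}~\cite{EdelmanReiner1998}. Sphericity for cyclic polytopes is
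due to \textsc{Rambau} \& \textsc{Santos}~\cite{RambauSantos2000}. The problem
for arbitrary projections of polytopes was answered negatively by
\textsc{Rambau} \& \textsc{Ziegler}~\cite{RambauZiegler1996};
see~\cite{Reiner1999} for a survey. For point sets, \textsc{Santos} found
disconnected flip graphs in dimension six~\cite{Santos2000}, then in dimension
five~\cite{Santos2005}, and then in general position in dimension
six~\cite{Santos2006}. The last example also yields a disconnected Baues poset.
Later examples, such as the products of simplices of
\textsc{Liu}~\cite{Liu1}, have higher dimension. Dimensions three and four are
left open in~\cite{Santos2006,DRS2010}, and we know of no later solution in
either of them.

\begin{Theorem}\label{thm:four}
For every $n\ge48$ there is a set of $n$ points in general position in $\R^4$
whose flip graph is disconnected. For $n=48$ its Baues poset is disconnected
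as well.
\end{Theorem}

We prove this in Section~\ref{sec:base}. It is the base case for the
following theorem, in which repeated points are allowed.

\begin{Theorem}\label{thm:all}
Let $d\ge4$ and $n\ge d+44$. There is a configuration of $n$ points in $\R^d$
whose Baues poset has the homotopy type of the $(n-d-44)$-fold suspension of a
disconnected space. In particular, it is not homotopy equivalent to an
$(n-d-2)$-sphere.
\end{Theorem}

\begin{proof}
We use induction on $n-d$. Forming a pyramid raises $n$ and $d$ by one and
does not change the poset of subdivisions. So the case $n-d=44$ follows from
Theorem~\ref{thm:four}.

For the induction step, let $A'$ arise from $A$ by adding a new label $a'$ at
the position of some $a\in A$. In a subdivision of $A'$, all cells that meet
$\{a,a'\}$ meet it in the same subset, because cells meet properly. Hence the
following rules, applied to every cell, define order-preserving maps between
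$P=\mathcal S(A')$ and $Q=\mathcal S(A)$:
\begin{align*}
  f:P\to Q &\quad\text{replaces $a'$ by $a$},\\
  i:Q\to P &\quad\text{changes nothing},\\
  j:Q\to P &\quad\text{replaces $a$ by $a'$},\\
  h:Q\to P &\quad\text{replaces $a$ by both $a$ and $a'$}.
\end{align*}
Assumptions \ref{itm:sections} and \ref{itm:above} of Lemma~\ref{lem:susp}
are immediate. A subdivision is green if it does not use $a'$, and red if it
does not use~$a$; this gives~\ref{itm:ideals}. A subdivision in the fiber over
$\{A\}$ has a single cell, which is $A'$, $A'\setminus\{a\}$, or
$A'\setminus\{a'\}$; this gives~\ref{itm:fiber}. Thus the Baues poset of $A'$
is, up to homotopy, the suspension of that of~$A$.

The resulting poset has non-zero reduced homology in degree $n-d-44$, which
an $(n-d-2)$-sphere does not have.
\end{proof}

\section{The Base Case}\label{sec:base}

We identify $\R^4$ with the quaternions $q=q_0+q_1\qi+q_2\qj+q_3\qk$, so that
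\begin{displaymath}
  q\qi=-q_1+q_0\qi+q_3\qj-q_2\qk .
\end{displaymath}
The multiplicative group
\begin{displaymath}
  V=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}\cup
  \bigl\{\tfrac12(\pm1\pm\qi\pm\qj\pm\qk)\bigr\}
\end{displaymath}
is the vertex set of a regular $24$-cell~$D$. Distinct vertices have inner
product at most~$\frac12$, with equality exactly for the edges. The facets of
$D$ are the octahedra $F_v=vF_1$ for $v\in V$, where $F_1$ has the vertices
$s=1$, $t=\qi$, and
\begin{align*}
  a_1&=\tfrac12(1+\qi+\qj+\qk), & a_2&=\tfrac12(1+\qi+\qj-\qk),\\
  a_3&=\tfrac12(1+\qi-\qj-\qk), & a_4&=\tfrac12(1+\qi-\qj+\qk).
\end{align*}
For a facet $F$, let $\nu_F$ be the linear functional that equals $1$ on~$F$.
On the vertices outside $F$ it takes the values $0$ and~$-1$. The six facets
through the vertex $1$ have the functionals $q_0\pm q_1$, $q_0\pm q_2$,
$q_0\pm q_3$, and $\nu_{F_1}=q_0+q_1$.

We orient an edge from $v$ to $u$, and write $v\to u$, if
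$\langle v\qi,u\rangle>0$. In $F_1$ this gives
\begin{displaymath}
  s\to a_m\to t\quad(m=1,\dots,4),\qquad
  a_1\to a_2\to a_3\to a_4\to a_1 .
\end{displaymath}
Left multiplication by $V$ preserves the orientation. So every facet has a
\emph{source}, a \emph{sink}, and a cyclically oriented \emph{equator}. A
vertex $v$ is the source of $F_v$ and of no other facet, and all four arcs
leaving $v$ lie in~$F_v$. Conjugation by $(1+\qi)/\sqrt2$ also preserves $V$
and the orientation, and it permutes $a_1,\dots,a_4$ cyclically. All these
symmetries commute with $q\mapsto q\qi$. They act transitively on the arcs,
and on the pairs formed by a facet and a vertex of its equator.

Fix $n\ge48$ and $\rho=1.01$. For $\theta\ge0$, let $A_\theta$ consist of the
points
\begin{displaymath}
  v^-=v\quad\text{(green)},\qquad
  v^+=\rho v-\theta\,v\qi\quad\text{(red)}\qquad(v\in V),
\end{displaymath}
and of $n-48$ further green points at the origin. We first choose $\theta>0$
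sufficiently small. Then we let $A$ be a sufficiently small perturbation of
$A_\theta$ into general position, with the same labels and colors. The proofs
below use finitely many strict inequalities, and finitely many statements that
two polytopes spanned by fixed convex combinations of the points are disjoint.
Such a statement holds in $A$ if it holds in $A_0$, or if it holds in
$A_\theta$ for all small $\theta>0$. For instance, all green points lie in the
interior of $\conv A$.

A set of points \emph{lies over} a facet $F$ if it consists of points $v^\pm$
with $v\in F$. In $A_0$ its convex hull is then contained in the \emph{slab}
$\conv(F\cup\rho F)$, which misses the interior of~$D$. A \emph{crossed pair}
is a pair
\begin{displaymath}
  \{v^-,u^+\}\quad\text{with}\quad v\to u .
\end{displaymath}
We call a set of points \emph{tame} if it contains no crossed pair and, in
addition, is entirely green or lies over a facet. Subsets of tame sets are
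tame. A subdivision is \emph{tame} if all its cells are.

\begin{Lemma}\label{lem:exists}
The configuration $A$ has a tame triangulation.
\end{Lemma}

\begin{proof}
We begin in $A_0$. Cut every facet, with source $s$ and sink $t$, into the
four tetrahedra $\{s,p,q,t\}$, where $p\to q$ is an arc of its equator.
Triangulate the prism between such a tetrahedron and its $\rho$-fold multiple
by the staircase
\begin{align*}
  &\{s^+,s^-,p^-,q^-,t^-\}, && \{s^+,p^+,p^-,q^-,t^-\},\\
  &\{s^+,p^+,q^+,q^-,t^-\}, && \{s^+,p^+,q^+,t^+,t^-\}.
\end{align*}
The order $s,p,q,t$ agrees with the orientation, so these triangulations match
on common faces. In the slab over $F$, the four simplices of the first kind
form the pyramid over $F$ with apex~$s^+$. The four simplices of the last kind
form the pyramid over $\rho F$ with apex~$t^-$. Choose any triangulation of
$D$ with vertex set $V$. Retriangulate each pyramid of the first kind by
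joining $s^+$ to the induced triangulation of~$F$. We obtain a subdivision of
$A_0$ whose only non-simplicial cells are the $24$ outer pyramids. All its
interior $3$-faces are tetrahedra, and all its cells are tame.

Now pass to $A$. The perturbation subdivides each octahedral facet of $\rho D$
into tetrahedral facets of $\conv A$, and it keeps the triangles of $\rho D$
as faces. Replace the outer pyramid over $F$ by the joins of $t^-$ with those
facets of $\conv A$ that lie over~$F$. Keep all other simplices.

Every $3$-face that is not on the boundary of $\conv A$ now lies in exactly
two simplices, on opposite sides. If both simplices replace the same pyramid,
this holds because $t^-$ is an interior point of $\conv A$. Otherwise both
simplices are non-degenerate in $A_0$, and the property is inherited
from there. (A triangle of an octahedron spans a tetrahedron with any fourth
vertex.) Finally, a generic point near the origin is covered exactly once.
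These two properties imply that the simplices form a
triangulation~\cite[Section~4.5]{DRS2010}. It is tame by construction.
\end{proof}

In the next three lemmas, $T$ is an arbitrary tame triangulation of~$A$.

\begin{Lemma}\label{lem:source}
If a $4$-simplex of $T$ has exactly one red vertex $y^+$, then it lies
over~$F_y$.
\end{Lemma}

\begin{proof}
The simplex lies over a facet, which we may take to be~$F_1$. We must show
$y=s$. None of the four green vertices is of the form $p^-$ with $p\to y$.
This excludes $y=t$. Suppose that $y$ is on the equator, say $y=a_1$. Then the
green vertices are $a_1^-,a_2^-,a_3^-,t^-$.

The face $\tau=\{a_1^+,a_1^-,a_3^-,t^-\}$ has green vertices, so it is not on
the boundary. Hence $T$ has a second simplex $\tau\cup\{x\}$, and the
hyperplane of $\tau$ separates $x$ from~$a_2^-$. This simplex lies over $F_1$,
which is the only facet containing $a_1$ and~$a_3$. In $A_\theta$ the
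hyperplane of $\tau$ is the zero set of
\begin{displaymath}
  \ell(q)=q_2-q_3+\frac{\theta}{\rho-1}\,(q_0+q_1-1).
\end{displaymath}
We compute
\begin{gather*}
  \ell(a_2^-)=1,\qquad \ell(a_2^+)=\rho+\theta,\qquad \ell(a_3^+)=2\theta,\\
  \ell(s^+)=\theta\,\frac{\rho-1-\theta}{\rho-1},\qquad
  \ell(t^+)=\theta\,\frac{\rho-1+\theta}{\rho-1}.
\end{gather*}
All five values are positive. So $x$ is one of $s^-$, $a_4^-$, $a_4^+$. Then
$\tau\cup\{x\}$ contains the crossed pair $\{s^-,a_1^+\}$, $\{a_4^-,a_1^+\}$,
or $\{a_3^-,a_4^+\}$, respectively. This contradicts the tameness of~$T$.
\end{proof}

From now on, let $C$ be a cell of a subdivision that is refined by~$T$. The
simplices of $T$ that are subsets of $C$ then cover $\conv C$.

\begin{Lemma}\label{lem:crossed}
If $C$ contains a crossed pair, then it contains $v^-$ and $v^+$ for all
$v\in V$.
\end{Lemma}

\begin{proof}
For an arc $v\to u$ put $w=(v-u)\qi$. For $v=1$ and $u=a_1$ we get $w=a_4$. By
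symmetry, $w$ is always the predecessor of $u$ on the equator of~$F_v$. In
particular, $v\to w\to u$. Let
\begin{displaymath}
  x=(1-\alpha)\,v^-+\alpha\,u^+,\qquad\text{where }\alpha=\frac1{1+\rho}.
\end{displaymath}
We claim that every tame set $\sigma$ with $x\in\conv\sigma$ contains $v^+$,
$u^-$, and at least one of $w^-,w^+$.

We may assume $v=1$ and $u=a_1$. In $A_0$ the point $x$ is the crossing of the
diagonals of the trapezoid with vertices $v^\pm,u^\pm$, since there
$x=\alpha v^++(1-\alpha)u^-$ as well. It lies outside $D$, and it lies only in
the slabs over the three facets containing $v$ and~$u$. So $\sigma$ lies over
one of these facets, say~$F$. The trapezoid is a face of the slab, and
$\sigma$ does not contain both $v^-$ and~$u^+$. Consequently
$v^+,u^-\in\sigma$, and $\alpha v^++(1-\alpha)u^-$ is the only way to write
$x$ as a convex combination of $\sigma$ in~$A_0$.

Suppose that $\sigma$ contains neither $w^-$ nor $w^+$. Define
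\begin{displaymath}
  \psi(q)=
  \begin{cases}
    q_2-q_3 &\text{if $\nu_F=q_0+q_1$ or $\nu_F=q_0+q_2$},\\
    q_2-q_1 &\text{if $\nu_F=q_0+q_3$}.
  \end{cases}
\end{displaymath}
Then $\psi(v)=\psi(u)=0$ and $\psi(w)=-1$, and $\psi\ge0$ on all vertices of
$F$ other than~$w$. Assume that $x=\sum_{p\in\sigma}\lambda_pp$ is a convex
combination in $A_\theta$, for a sequence of values $\theta>0$ tending to
zero. Applying $\psi$ gives
\begin{displaymath}
  -\alpha\theta\,\psi(u\qi)\;\ge\;
  -\theta\sum_{y^+\in\sigma}\lambda_{y^+}\,\psi(y\qi).
\end{displaymath}
By the uniqueness just noted, $\lambda_{v^+}$ tends to $\alpha$, and the
coefficients of the other red points tend to zero. Dividing by $\theta$ and
passing to the limit, we get $\psi(w)=\psi(v\qi)-\psi(u\qi)\ge0$, which is
false. Hence $x\notin\conv\sigma$ in $A_\theta$ for all small $\theta>0$, and
therefore also in~$A$. This proves the claim.

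Call an arc $v\to u$ \emph{full} if $v^-,u^+\in C$. In this case
$x\in\conv C$, so $x$ lies in a simplex of $T$ that is a subset of~$C$. By the
claim, $C$ contains all four points $v^\pm,u^\pm$, and one of $w^-,w^+$. The
latter makes one of the arcs $w\to u$ and $v\to w$ full. The same argument for
that arc shows that $C$ contains both $w^-$ and~$w^+$. So both arcs are full.

Iterating around the equator of $F_v$, we see that all arcs leaving $v$ are
full, and that some full arc leaves each successor of~$v$. The graph of $D$ is
connected, and each vertex has four incoming and four outgoing arcs. So it is
strongly connected, and all arcs are full.
\end{proof}

\begin{Lemma}\label{lem:tame}
If $C$ contains no crossed pair, then it is tame.
\end{Lemma}

\begin{proof}
Suppose not. Then $C$ contains a red point and lies over no facet. Let $v^+$
be any red point of~$C$. We call a convex combination $b$ of points of $C$
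\emph{admissible} if in $A_0$ we have
\begin{displaymath}
  \nu_F(b)\le0.95\qquad\text{for the six facets $F$ containing $v$}.
\end{displaymath}
For each of these facets, choose a point of $C$ that does not lie over it. The
average $b_0$ of the six chosen points is admissible, because
$\nu_F(b_0)\le\frac56\rho$. We shall use only $b_0$ and one further admissible
point, so that only finitely many combinations occur.

For admissible $b$ put $z=\frac34v^++\frac14b$. In $A_0$ we have
$\nu_F(z)\le0.995$ if $v\in F$, and $\nu_F(z)\le\frac14\rho$ otherwise. Thus
$z$ lies in the interior of~$D$. Moreover,
$\langle y,v\rangle\ge\frac12\rho>\frac12$ for all $y$ on the segment
$[v^+,z]$. In $A$ this has the following consequences, which remain valid when
$z$ is moved slightly:
\begin{enumerate}
\item[(a)] Every simplex of $T$ containing $z$ lies over no facet, and hence
  is green.
\item[(b)] Every green set whose convex hull meets $[v^+,z]$ contains~$v^-$.
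\end{enumerate}
Apply this with $b=b_0$ to a simplex of $T$ that contains $z$ and is a subset
of~$C$. We find that $C$ contains a green point $g$ that does not lie
over~$F_v$. We also find that $v^-\in C$. Since $v^+$ was arbitrary,
\begin{equation}\label{eq:both}
  y^+\in C\quad\text{implies}\quad y^-\in C.
\end{equation}

Next we show that, for each of our admissible points $b$, the segment
$[v^+,z]$ meets the convex hull of the green points over~$F_v$. Take a generic
point $z'$ in the interior of $\conv C$, close to $z$, and walk from $z'$
straight to~$v^+$. We pass through $4$-simplices of $T$ that are subsets of
$C$, and consecutive ones share a tetrahedron. The first simplex is green
by~(a), and the last one contains~$v^+$. Consider the first simplex that is
not green. We enter it through a green tetrahedron $\tau$, and its remaining
vertex is some $y^+\in C$. By Lemma~\ref{lem:source} it lies over~$F_y$, and
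by (b) we have $v^-\in\tau$. So $v$ is a vertex of~$F_y$.

If $v$ is on the equator of $F_y$, then $y\to v$, and by \eqref{eq:both} the
cell $C$ contains the crossed pair $\{y^-,v^+\}$. If $v$ is the sink of $F_y$,
then $\tau$ contains $p^-$ for some vertex $p$ of the equator, and
$\{p^-,v^+\}$ is a crossed pair in~$C$. Therefore $y=v$, and $\tau$ lies
over~$F_v$. Letting $z'$ tend to $z$ proves the assertion.

It remains to choose $b$ so that this assertion fails. We may assume $v=1$.
Consider the four functionals
\begin{displaymath}
  \varphi(q)=\pm q_2-q_1\qquad\text{and}\qquad\varphi(q)=\pm q_3-q_1 .
\end{displaymath}
Each of them satisfies $\varphi\le0$ on $F_1$ and $\varphi\ge-1$ on $V$, and
in $A_\theta$ we have $\varphi(v^+)=\theta$. We distinguish two cases,
according to the position of $g$ in~$A_0$.

If $g$ is the origin or has negative real part, then $b=g$ is admissible, and
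one of the four functionals satisfies $\varphi(b)\ge0$. This also holds in
$A_\theta$, because green points do not depend on~$\theta$.

Otherwise $g$ is one of $-\qi$, $\pm\qj$, $\pm\qk$,
$\frac12(1-\qi\pm\qj\pm\qk)$, since it does not lie over~$F_1$. Then one of the
four functionals satisfies $\varphi(g)=1$. Put $b=\frac23g+\frac13b_0$. In
$A_0$ we have
\begin{displaymath}
  \nu_F(b)\le\tfrac23+\tfrac5{18}\rho<0.95\quad\text{for all $F\ni v$},
  \qquad
  \varphi(b)\ge\tfrac23-\tfrac13\rho>0 .
\end{displaymath}

In both cases $b$ is admissible, and in $A_\theta$ the functional $\varphi$ is
positive on the whole segment $[v^+,z]$. So this segment is disjoint from the
convex hull of the green points over $F_1$, first in $A_\theta$ and then
in~$A$. This contradicts the assertion above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
By Lemma~\ref{lem:exists}, the configuration $A$ has a tame triangulation. It
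also has one that is not tame: triangulate the red points alone, and note that
a simplex containing the origin lies over no facet.

Let $T$ be a tame triangulation. By Lemmas \ref{lem:crossed}
and~\ref{lem:tame}, every cell of a subdivision refined by $T$ is tame or
contains all $48$ points~$v^\pm$. The cells of a subdivision that describes a
flip have at most six points, so they are tame. Hence flips preserve tameness,
and the flip graph of $A$ is disconnected.

Now let $n=48$. The tame subdivisions form an order ideal in the Baues poset.
Suppose that a tame subdivision refines a subdivision $S\ne\{A\}$. Then some
tame triangulation refines $S$, and no cell of $S$ contains all $48$ points.
So $S$ is tame. Thus the tame subdivisions form an order filter as well. They
are therefore a union of connected components, and this union is neither empty
nor the whole poset.
\end{proof}

\end{document}
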